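\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Rigidity of stable Lyapunov exponents\\ for special Anosov maps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a $C^{1+\alpha}$ Anosov covering map of $\T^d$ which is topologically conjugate to its linearization $A$. We prove that if $A$ has no invertible factor, then the conjugacy is differentiable along stable leaves and $f$ has the stable Lyapunov exponents of $A$. When $f$ is $C^\infty$, the conjugacy is $C^\infty$ along stable leaves and the unstable bundle is $C^\infty$. Nothing is assumed about the stable dimension, the stable spectrum or the distance from $f$ to $A$, and the hypothesis on $A$ is necessary. For irreducible $A$ we prove a converse. We also obtain a global rigidity theorem for abelian-by-cyclic actions on $\T^d$.
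\end{abstract}

\section{Introduction}\label{sec:intro}

A local diffeomorphism $f$ of $\T^d$ is an \emph{Anosov map} if its lift $F:\R^d\to\R^d$ is uniformly hyperbolic. That is, there are a $DF$-invariant splitting $T\R^d=E^s\oplus E^u$ and constants $C>0$, $0<\kappa<1$ with
$$
\|DF^n|_{E^s}\|\le C\kappa^n,\qquad \|DF^{-n}|_{E^u}\|\le C\kappa^n,\qquad n\ge0.
$$
We always assume $\nu=\dim E^s\ge1$. The bundle $E^s$ descends to $\T^d$. The bundle $E^u$ need not, because the unstable direction at a point may depend on the choice of a past. If it does descend, $f$ is called \emph{special}.

The action of $f$ on $\pi_1(\T^d)$ is a hyperbolic integer matrix $A$, the \emph{linearization} of $f$. We write $L^s$ and $L^u$ for its stable and unstable subspaces. Ma\~n\'e and Pugh \cite{MP} and Przytycki \cite{P} showed that non-invertible Anosov maps with $\nu\ge1$ are not structurally stable. In fact $f$ is topologically conjugate to $A$ exactly when it is special \cite{AH,MT}. For diffeomorphisms a conjugacy always exists, and it does not determine the Lyapunov exponents. For non-invertible maps its existence is a strong constraint, which leads to the following question.

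\begin{question}\label{q}
For which $A$ must a special Anosov map have the stable Lyapunov exponents of $A$? Must the conjugacy then be smooth along stable leaves?
\end{question}

The closest earlier result is due to An, Gan, Gu and Shi. We call $A$ \emph{irreducible} if its characteristic polynomial is irreducible over $\Q$.

\begin{theorem*}[\cite{AGGS}]
Let $f$ be a non-invertible $C^{1+\alpha}$ Anosov map with irreducible linearization $A$. Assume either that $\nu=1$, or that $f$ is $C^1$-close to $A$ and the stable eigenvalues of $A$ are real with distinct moduli. Then $f$ is special if and only if all its periodic points have the stable Lyapunov exponents of $A$. In that case the conjugacy is smooth along stable leaves.
\end{theorem*}

Gu and Shi \cite{GuS} treated conjugacies between two nonlinear maps of $\T^2$. Gu and Li \cite{GL} treated nilmanifolds with $\nu=1$, and Gu and Xia \cite{GX} studied semi-conjugacies for maps derived from Anosov. For diffeomorphisms with a strong stable foliation there are analogous theorems under bunching or closeness assumptions \cite{GoS,KS1}. As far as we know, Question \ref{q} has remained open for $\nu\ge2$ outside the perturbative setting.

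Call $A$ \emph{totally non-invertible} if no nonconstant monic factor in $\Z[t]$ of its characteristic polynomial has constant term $\pm1$. Equivalently, $A$ induces an automorphism on no nontrivial quotient torus. Every irreducible $A$ with $|\det A|\ge2$ is totally non-invertible. Our main result answers Question \ref{q}.

\begin{theorem}\label{thm:main}
Let $f$ be a special $C^{1+\alpha}$ Anosov map of $\T^d$ with totally non-invertible linearization $A$, and let $h$ be the conjugacy, $h\circ f=A\circ h$.
\begin{enumerate}
\item For some $\beta>0$, $h$ is a $C^{1+\beta}$ diffeomorphism along every stable leaf, and $Dh|_{E^s}$ is a continuous conjugacy from $Df|_{E^s}$ to $A|_{L^s}$. In particular, every orbit of $f$ has the stable Lyapunov exponents of $A$, with multiplicities.
\item If $f$ is $C^\infty$, then $h$ is $C^\infty$ along stable leaves and $E^u$ is a $C^\infty$ subbundle of $T\T^d$.
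\end{enumerate}
\end{theorem}

\begin{remark}
The matrix $A$ may be reducible, and it may have complex eigenvalues or Jordan blocks. No domination or bunching inside $E^s$ is assumed. For every hyperbolic $A$ which is not totally non-invertible the conclusion fails, see Proposition \ref{prop:sharp}.
\end{remark}

For irreducible $A$ we prove conversely that $f$ is special whenever $Df|_{E^s}$ is continuously cohomologous to $A|_{L^s}$. The resulting equivalent conditions are listed in Theorem \ref{thm:equiv}. One of them removes the closeness assumption from \cite{AGGS}.

\begin{corollary}\label{cor:simple}
Let $f$ be a non-invertible $C^{1+\alpha}$ Anosov map whose linearization $A$ is irreducible and has real stable eigenvalues of distinct moduli. Then $f$ is special if and only if all its periodic points have the stable Lyapunov exponents of $A$.
\end{corollary}

The proof of Theorem \ref{thm:main} rests on translations of $\T^d$ which remain smooth after conjugation by $h$. Such translations also occur in actions of abelian-by-cyclic groups that contain an Anosov diffeomorphism and are topologically conjugate to affine actions. Wilkinson and Xue \cite{WX} proved that the conjugacy is differentiable for typical rotation vectors, when the Anosov element is $C^1$-close to an automorphism with simple real spectrum. Hurtado and Xue \cite{HX} proved global rigidity on $\T^2$. For $C^\infty$ actions we obtain a global result in every dimension.

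\begin{theorem}\label{thm:abc}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of $\T^d$, conjugate to $A$ by $h$. Let $\rho\in\R^d$ be such that $y\mapsto h^{-1}(h(y)+\rho)$ is $C^\infty$. Assume that for every $m\in\Z^d\setminus\{0\}$, the sequence $\langle m,A^n\rho\rangle$ tends to $0$ modulo $1$ neither as $n\to+\infty$ nor as $n\to-\infty$. Then $h$ is a $C^\infty$ diffeomorphism.
\end{theorem}

The assumption on $\rho$ holds whenever both half-orbits of $\rho$ are dense in $\T^d$, hence for almost every $\rho$. For irreducible $A$ it only excludes $\Q^d+L^s$ and $\Q^d+L^u$.

Our starting point is the argument by which Gan and Shi \cite{GS}, developing an idea of Gogolev, proved rigidity of center exponents on $\T^3$. They take a center arc at a periodic point with nearly extremal exponent and move it close to another periodic point, by a holonomy which is a translation in linear coordinates. A Diophantine estimate makes the new arc follow the second orbit for a definite fraction of the time, and extremality controls the rest of the time. In \cite{AGGS} the holonomy was replaced by a change of preimage.

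Lengths of arcs do not detect the individual exponents of a non-conformal bundle. We therefore run the argument with the $k$-dimensional Hausdorff content of stable discs, which obeys the covering estimate of Douady and Oesterl\'e \cite{DO}, and treat all $k$ together by convexity. A theorem of DeWitt and Gogolev \cite{DG} then provides a dominated splitting. From it we derive uniform bounds for the deck transformations of all $f^n$, and we recover $h$ by averaging, as in Herman's formula for circle diffeomorphisms. Obtaining smooth translations as limits of smooth maps is an idea of Katok and Spatzier \cite{KSp}. In place of their normal forms we use an interpolation estimate in the spirit of de la Llave \cite{L}.

\medskip
\noindent{\bf Organization of the paper:} Section \ref{sec:conj} collects facts about the conjugacy and the results that we quote. Section \ref{sec:int} proves the converse for irreducible $A$. Section \ref{sec:exp} shows that all periodic points of a special map have the same stable exponents. Section \ref{sec:smooth} proves Theorems \ref{thm:main} and \ref{thm:abc}. Section \ref{sec:equiv} contains the equivalent conditions and the sharpness statement.

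\section{Conjugacy and deck transformations}\label{sec:conj}

Let $f$ be a $C^{1+\alpha}$ Anosov map with lift $F$, so that $F(y+m)=F(y)+Am$ for $m\in\Z^d$. Let $X$ be the compact space of full orbits $\hat y=(y_n)_{n\in\Z}$ of $f$, with the metric $\sum_n2^{-|n|}d(y_n,y_n')$ and the shift $\sigma$.

\begin{lemma}[\cite{AH,MT}, see also \cite{AGGS}]\label{lem:H}
The shift $\sigma$ is transitive, and $\dim L^s=\nu$. There is a unique homeomorphism $H$ of $\R^d$ with $H\circ F=A\circ H$ and $H-\Id$ bounded. Both $H$ and $\Psi=H^{-1}$ are uniformly continuous, and $H$ maps the stable and unstable leaves of $F$ onto the translates of $L^s$ and $L^u$. The following are equivalent:
\begin{itemize}
\item $f$ is special;
\item $f$ is topologically conjugate to $A$;
\item $H(y+m)=H(y)+m$ for all $y\in\R^d$ and $m\in\Z^d$.
\end{itemize}
\end{lemma}

In the special case, $h$ denotes the homeomorphism of $\T^d$ induced by $H$.

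Let $\cF^s$ be the stable foliation of $F$. It is invariant under $\Z^d$, and $E^s$ is H\"older continuous. For a fixed small $a>0$, the \emph{local leaf} of $y$ is the image of a chart
$$
\Phi_y:\{\xi\in E^s(y):|\xi|\le a\}\to\cF^s(y),\qquad \Phi_y(0)=y,
$$
which inverts the orthogonal projection. These charts are $2$-Lipschitz and depend continuously on $y$. They are uniformly $C^{1+\alpha}$, and uniformly $C^\infty$ if $f$ is $C^\infty$. Near $0$ we write $F^n_y=\Phi_{F^ny}^{-1}\circ F^n\circ\Phi_y$. A map $u$ is \emph{$C^r$ along $\cF^s$} if the maps $u\circ\Phi_y-u(y)$ are bounded in $C^r$, uniformly in $y$.

\begin{lemma}\label{lem:local}
Let $\cF$ be $\cF^s$ or a strong stable foliation of $F$. Suppose that $H$ maps its leaves onto the translates of a subspace $V$ of the same dimension. Then the image under $H$ of the local leaf of $y$ contains a ball of uniform radius around $H(y)$ in $H(y)+V$.

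Consequently, a point of $\cF(y)$ which is close enough to $y$ in $\R^d$ lies in the local leaf of $y$. Moreover, the leaf distance from $\Psi(x)$ to $\Psi(x+t)$ is uniformly bounded for bounded $t\in V$.
\end{lemma}

\begin{proof}
The boundary of the local leaf is uniformly far from $y$. Since $\Psi$ is uniformly continuous, its image is uniformly far from $H(y)$. The image of the interior is open in $H(y)+V$ by invariance of domain, so by connectedness it contains a uniform ball. The first consequence follows from the uniform continuity of $H$, and the second by cutting $t$ into short pieces.
\end{proof}

When $f$ is special, we put
$$
R_v(y)=\Psi(H(y)+v),\qquad v\in\R^d.
$$
This is a transitive action of $\R^d$ by a uniformly equicontinuous family of homeomorphisms, which permute the stable leaves. We have $R_m(y)=y+m$ for $m\in\Z^d$, and $F\circ R_v=R_{Av}\circ F$. In particular,
\begin{equation}\label{eq:deck}
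F^n(R_v(y))=F^n(y)+A^nv\qquad\text{for }v\in A^{-n}\Z^d.
\end{equation}
For such $v$, the map $R_v$ lifts a deck transformation of $f^n$ and is as smooth as $f$.

\begin{lemma}\label{lem:average}
Let $f$ be special. Let $r=1+\beta$ with $0<\beta<\min(\alpha,1)$, or let $r=\infty$ if $f$ is $C^\infty$. Suppose that for $v$ in a dense subset of $\R^d$, the maps $R_v$ are $C^r$ along $\cF^s$ with bounds independent of $v$. Then $H$ is $C^r$ along $\cF^s$, and $DH|_{E^s}:E^s\to L^s$ is continuous and everywhere invertible.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem the bounds hold for all $v$, and the leafwise derivatives of $R_v$ at $y$ are continuous in $(v,y)$. We have $R_v(y)-v=H(y)+(\Psi-\Id)(H(y)+v)$, and $\Psi-\Id$ is $\Z^d$-periodic. Hence
$$
H(y)=\int_{[0,1]^d}\big(R_v(y)-v\big)\,dv+\text{const},
$$
which gives the regularity of $H$. Each $R_v$ is a diffeomorphism between stable leaves, with inverse $R_{-v}$, and $H\circ R_v=H+v$. So $DH|_{E^s}$ has constant rank. An injective map of constant rank is an immersion.
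\end{proof}

We use two results on cocycles, due to Kalinin and to DeWitt and Gogolev.

\begin{theorem}[\cite{K,DG}]\label{thm:cocycle}
Let $\mathcal A$ be a H\"older continuous invertible linear cocycle on a vector bundle over $(X,\sigma)$.
\begin{enumerate}
\item If all Lyapunov exponents at periodic points lie in $[\chi_-,\chi_+]$, then for every $\e>0$ there is $C$ such that
$$
C^{-1}e^{n(\chi_--\e)}|w|\le|\mathcal A^nw|\le Ce^{n(\chi_++\e)}|w|\qquad\text{for all $w$ and all }n\ge0.
$$
\item Suppose that all periodic points have the same exponents with the same multiplicities, and let $\chi_1>\dots>\chi_l$ be the distinct values. Then there is an invariant H\"older splitting $E_1\oplus\dots\oplus E_l$ such that the periodic exponents on $E_i$ equal $\chi_i$.
\end{enumerate}
\end{theorem}

The cited papers cover cocycles over transitive subshifts of finite type. The statements pass to $X$ through a Markov coding \cite{QXZ}. The splitting descends because, by item 1, it is determined by the growth rates of vectors. An invariant splitting with uniformly separated growth rates is H\"older by the standard argument \cite[Section 6.1]{BS}.

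We also use Journ\'e's lemma \cite{J}: a function which is uniformly $C^\infty$ along each of two transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$.

\section{Integrability of the unstable bundle}\label{sec:int}

We say that $Df|_{E^s}$ is \emph{cohomologous to $A|_{L^s}$} if there are linear isomorphisms $\Gamma(\hat y):E^s(y_0)\to L^s$, continuous in $\hat y\in X$, with $\Gamma(\sigma\hat y)\circ Df=A\circ\Gamma(\hat y)$.

The next proposition is a non-invertible counterpart of the global rigidity theorem in \cite{KS2}. Its proof follows Gogolev's induction from slow to fast directions \cite{G}. It ends, as in \cite[Section 3]{GS}, by adding up a constant twist until it contradicts the boundedness of $H-\Id$.

\begin{proposition}\label{prop:converse}
If $A$ is irreducible and $Df|_{E^s}$ is cohomologous to $A|_{L^s}$, then $f$ is special.
\end{proposition}

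\begin{proof}
Split $L^s=L_1\oplus\dots\oplus L_l$ according to the moduli $\mu_1>\dots>\mu_l$ of the eigenvalues, with projections $\pi_i$. Write $L_{\ge i}=L_i\oplus\dots\oplus L_l$, and similarly for other partial sums. By irreducibility $A$ is diagonalizable over $\mathbb C$, so $A|_{L_i}$ is $\mu_i$ times an isometry for a suitable inner product. Also by irreducibility, $L_i+\Z^d$ is dense in $\R^d$. Hence so is $L_i+A^n\Z^d$ for every $n$.

Call a bounded uniformly continuous function $g$ on $\R^d$ \emph{limit periodic} if
$$
\sup\{|g(x+m)-g(x)|:x\in\R^d,\ m\in A^n\Z^d\}\to0\qquad\text{as }n\to\infty.
$$
A limit periodic function which is invariant under some $L_i$ is constant. For $m\in\Z^d$, define the twist
$$
\delta_m(x)=H(\Psi(x)+m)-x-m.
$$
Then $|\delta_m|\le2\sup|H-\Id|$ and $\delta_{Am}(Ax)=A\delta_m(x)$. It follows that $\delta_m$ takes values in $L^s$, and that it is uniformly small for $m\in A^n\Z^d$ with $n$ large. Therefore $H-\Id$ is limit periodic. So is $\Psi-\Id$, because $\Psi(x)+m=\Psi(x+m+\delta_m(x))$. So is each $\delta_m$, because $\delta_m(x)=(H-\Id)(\Psi(x)+m)-(H-\Id)(\Psi(x))$.

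The space $E_{\ge i}=\Gamma(\hat y)^{-1}L_{\ge i}$ consists of the stable vectors with $|Df^nw|=O(\mu_i^n)$, so it depends only on $y_0$. It is tangent to a $\Z^d$-invariant strong stable foliation $\cF_i$ of $F$ \cite{HPS}, and $\|DF^n|_{E_{\ge i}}\|\le C\mu_i^n$.

The map $\omega_i=\pi_i\Gamma(\hat y)|_{E_{\ge i}}$ also depends only on $y_0$. Indeed, for two orbits through $y_0$ these maps differ by some $T\in{\rm GL}(L_i)$. The two orbits are forward asymptotic in $X$, so $A^nTA^{-n}\to\Id$, and conformality gives $T=\Id$. Extend $\omega_i$ by zero on the orthogonal complement of $E_{\ge i}$. This gives a continuous periodic $1$-form on $\R^d$ with values in $L_i$, and $F^*\omega_i=A\omega_i$ on $E_{\ge i}$.

Let $\gamma$ be a path from $y$ to $z$ in a leaf of $\cF_i$. Since $F^n\gamma$ has length $O(\mu_i^n)$,
$$
I_i(y,z):=\int_\gamma\omega_i=A^{-n}\int_{F^n\gamma}\omega_i=\lim_{n\to\infty}A^{-n}\,\omega_i(F^ny)(F^nz-F^ny),
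$$
and the limit is uniform over paths of bounded length. So $I_i$ does not depend on $\gamma$, and it is uniformly continuous on pairs at bounded leaf distance. Also $I_i(y+m,z+m)=I_i(y,z)$ for $m\in\Z^d$.

\begin{claim}\label{clm:linear}
For each $i$, $H$ maps the leaves of $\cF_i$ onto the translates of $L_{\ge i}$. Moreover, there is $D_i\in{\rm GL}(L_i)$ such that $I_i(y,z)=D_i\pi_i(H(z)-H(y))$ for $z\in\cF_i(y)$.
\end{claim}

\begin{proof}[Proof of the claim]
The first assertion holds for $i=1$. Assume it for $i$, and put
$$
b(x,t)=I_i(\Psi(x),\Psi(x+t)),\qquad t\in L_{\ge i}.
$$
By Lemma \ref{lem:local}, $b$ is bounded for bounded $t$, and it is limit periodic in $x$. It satisfies
\begin{equation}\label{eq:b}
b(x,s+t)=b(x,s)+b(x+s,t),\qquad b(Ax,At)=Ab(x,t).
\end{equation}
Rescaling by powers of $A$ gives $|b(x,t)|\le C|t|$ for $t\in L_i$. So $b(0,\cdot)$ is Lipschitz on $L_i$. By Rademacher's theorem there are a point $x$ and a linear map $D_i$ with $b(x,t)=D_it+o(|t|)$ as $t\to0$ in $L_i$.

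Choose $n_j\to\infty$ with $(A/\mu_i)^{n_j}|_{L_i}\to\Id$, and let $x_j=A^{-n_j}x$. By \eqref{eq:b}, $b(x_j+s,t)\to D_it$ locally uniformly in $s,t\in L_i$. Given $n$ and $\e$, there is a ball $B\subset L_i$ such that $x_j+B+A^n\Z^d$ is $\e$-dense in $\R^d$ for all $j$. Limit periodicity now gives $b(x',t)=D_it$ for all $x'\in\R^d$ and $t\in L_i$.

By \eqref{eq:b}, for every $t\in L_{\ge i}$ the function $b(\cdot,t)$ is then invariant under $L_i$, hence constant. So $b$ is a linear map $L_{\ge i}\to L_i$ which commutes with $A$. It must vanish on $L_{>i}$, and this is the stated formula. As $I_i(y,\cdot)$ is a submersion, $D_i$ is invertible.

Finally, $I_i(y,\cdot)$ vanishes on $\cF_{i+1}(y)$. So $H$ maps each leaf of $\cF_{i+1}$ into a translate of $L_{>i}$. The images are open by invariance of domain, and they partition these connected translates. This proves the first assertion for $i+1$.
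\end{proof}

The claim and the $\Z^d$-invariance of $I_i$ show that $\pi_i\delta_m$ is invariant under $L_i$, hence constant. Thus $\delta_m$ is a constant vector, and $H(y+km)=H(y)+km+k\delta_m$ for all $k\ge1$. Since $H-\Id$ is bounded, $\delta_m=0$. By Lemma \ref{lem:H}, $f$ is special.
\end{proof}

\section{Rigidity of stable Lyapunov exponents}\label{sec:exp}

In this section $f$ is special and $A$ is totally non-invertible. For a periodic point $p$, let $\lambda_1(p)\ge\dots\ge\lambda_\nu(p)$ be its stable exponents. Put $\Lambda_0(p)=0$ and
$$
\Lambda_k(p)=\lambda_1(p)+\dots+\lambda_k(p),\qquad \Lambda_k^+=\sup_p\Lambda_k(p),\qquad J_k^N(y)=\big\|{\wedge^k}DF^N|_{E^s(y)}\big\|.
$$
We call $k\ge1$ a \emph{gap} of $p$ if $k=\nu$ or $\lambda_k(p)>\lambda_{k+1}(p)$.

The first lemma supplies the Diophantine estimate. Exponential density of preimages already appears in \cite{AGGS,GL}; we include a short proof.

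\begin{lemma}\label{lem:dense}
There is $C_0$ such that $A^{-n}\Z^d$ is $C_02^{-n/d}$-dense in $\R^d$ for every $n\ge0$.
\end{lemma}

\begin{proof}
Let $B$ be the transpose of $A$. The dual lattice of $A^{-n}\Z^d$ is $B^n\Z^d$. By the transference theorem \cite{C}, the covering radius of a lattice times the length of a shortest nonzero dual vector is bounded in terms of $d$. So it suffices to show that $|w|\ge c2^{n/d}$ for $w=B^nu$ with $u\in\Z^d\setminus\{0\}$.

Let $V$ be the span of the $B$-orbit of $u$, and let $j=\dim V$. The characteristic polynomial of $B|_V$ is a monic integer factor of that of $A$, so $|\det B|_V|\ge2$. The multivector $u\wedge Bu\wedge\dots\wedge B^{j-1}u$ is integral and nonzero. Hence
$$
2^n\le|\det B|_V|^n\,|u\wedge\dots\wedge B^{j-1}u|=|w\wedge\dots\wedge B^{j-1}w|\le C|w|^d.\qedhere
$$
\end{proof}

The \emph{$k$-dimensional Hausdorff content} of a set $S$ is
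$$
\cC_k(S)=\inf\Big\{\sum_j({\rm diam}\,U_j)^k:\ S\subset\bigcup_jU_j\Big\}.
$$
A $c$-Lipschitz map multiplies it by at most $c^k$. On subsets of $\R^k$ it is at least the Lebesgue measure.

\begin{lemma}\label{lem:upper}
There is $K=K(d)$ with the following property. For every $N\ge1$ there is $\eta>0$ such that for all $y$, all $1\le k\le\nu$ and all $S\subset\cF^s(y)\cap B(y,\eta)$,
$$
\cC_k(F^NS)\le K\,J^N_k(y)\,\cC_k(S).
$$
\end{lemma}

\begin{proof}
Let $P=DF^N|_{E^s(y)}$, with singular values $s_1\ge\dots\ge s_\nu$. For small $\eta$, the set $S$ lies in the local leaf of $y$ by Lemma \ref{lem:local}, and $\|DF^N_y-P\|\le s_\nu/2$ on the $\eta$-ball. Then $F^N_y\circ P^{-1}$ is $\frac32$-Lipschitz on the image of this ball under $P$. Since $\Phi_y^{-1}$ is $1$-Lipschitz and $\Phi_{F^Ny}$ is $2$-Lipschitz, it suffices to treat the linear map $P$.

The image under $P$ of a set of diameter $r$ lies in a box with sides $s_1r,\dots,s_\nu r$. This box is covered by at most $\prod_{j\le k}(2s_j/s_k)$ cubes of side $s_kr$. The $k$-th powers of their diameters add up to at most $(2\sqrt\nu)^ks_1\cdots s_k\,r^k$. Finally, $s_1\cdots s_k=J_k^N(y)$.
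\end{proof}

\begin{lemma}\label{lem:lower}
Let $p$ have period $\tau$, let $k$ be a gap of $p$, and let $U$ be a neighborhood of a lift $\tilde p$ in $\cF^s(\tilde p)$. For every $\e>0$ there is $c>0$ such that
$$
\cC_k(F^nU)\ge c\,e^{n(\Lambda_k(p)-\e)}\qquad\text{for all positive multiples $n$ of $\tau$}.
$$
\end{lemma}

\begin{proof}
Let $G$ be the lift of $f^\tau$ which fixes $\tilde p$. Then $G^j$ and $F^{j\tau}$ differ by an integer translation. Let $V\subset E^s(p)$ be the sum of the generalized eigenspaces for the first $k$ exponents. As $k$ is a gap, there is a locally invariant $C^1$ disc $D\subset\cF^s(\tilde p)$ tangent to $V$ at $\tilde p$ \cite[Section 5]{HPS}.

Since $G$ contracts the leaf, we can take $D$ arbitrarily small with $G(D)\subset D\subset U$. We may thus assume that the orthogonal projection to $V$ is a chart of $D$, in which the Jacobian of $G$ is at least $e^{\tau(\Lambda_k(p)-\e)}$. The projection of $G^j(D)$ then has $k$-dimensional volume at least $c\,e^{j\tau(\Lambda_k(p)-\e)}$. The projection is $1$-Lipschitz, so the same bound holds for the content.
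\end{proof}

\begin{proposition}\label{prop:exponents}
All periodic points of $f$ have the same stable Lyapunov exponents, with the same multiplicities.
\end{proposition}

\begin{proof}
Put $\theta=\log2/(2d\log\|A\|)$. Since $\|A\|^d\ge|\det A|\ge2$, we have $0<\theta\le1/2$.

\begin{claim}\label{clm:fraction}
If $p,q$ are periodic and $k$ is a gap of $p$, then $\Lambda_k(p)\le(1-\theta)\Lambda_k^++\theta\Lambda_k(q)$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix $\e>0$, and apply Theorem \ref{thm:cocycle}(1) to $\wedge^kDf|_{E^s}$. We find a large common multiple $N$ of the periods of $p$ and $q$, and a neighborhood $O$ of $q$, such that
$$
KJ^N_k\le e^{N(\Lambda_k^++\e)}\ \text{ on }\T^d,\qquad KJ_k^N\le e^{N(\Lambda_k(q)+\e)}\ \text{ on }O.
$$
Let $\eta$ be given by Lemma \ref{lem:upper}. Choose a ball $B\subset L^s$ around $0$ so small that
\begin{equation}\label{eq:small}
\Psi(x+A^jB)\subset B(\Psi(x),\eta)\qquad\text{for all }x\in\R^d,\ j\ge0.
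\end{equation}
Let $x_p$ and $x_q$ be the images under $H$ of lifts of $p$ and $q$, and put $U=\Psi(x_p+B)$.

Let $n$ be a large multiple of $N$. By Lemma \ref{lem:dense} there is $v\in A^{-n}\Z^d$ with $|x_p+v-x_q|\le C_02^{-n/d}$. Put $y=\Psi(x_p+v)$ and $U'=R_v(U)=\Psi(x_p+v+B)$. By \eqref{eq:deck}, $F^nU'$ is a translate of $F^nU$. Hence
\begin{equation}\label{eq:same}
\cC_k(F^nU')=\cC_k(F^nU).
\end{equation}

For $0\le j\le\theta n$ we have $|A^j(x_p+v-x_q)|\le C_02^{-n/(2d)}$. So when $n$ is large, $F^{iN}y$ projects into $O$ whenever $0\le iN\le\theta n$. This accounts for at least a fraction $\theta$ of the indices $0\le i<n/N$. By \eqref{eq:small}, Lemma \ref{lem:upper} applies to each set $F^{iN}U'$ at the point $F^{iN}y$. Since $\Lambda_k(q)\le\Lambda_k^+$, we get
$$
\cC_k(F^nU')\le(2\eta)^k\exp\Big(n\big((1-\theta)\Lambda_k^++\theta\Lambda_k(q)+\e\big)\Big).
$$
Compare this with \eqref{eq:same} and Lemma \ref{lem:lower}. Letting $n\to\infty$ and then $\e\to0$ proves the claim.
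\end{proof}

Let $\Delta\in[0,\infty)$ be the supremum of $\Lambda_k(p)-\Lambda_k(q)$ over all $k$ and all periodic $p,q$. By the claim,
\begin{equation}\label{eq:Delta}
\Lambda_k(p)-\Lambda_k(q)\le(1-\theta)\Delta
\end{equation}
when $k$ is a gap of $p$. This also holds for $k=0$. Between two consecutive such indices, $k\mapsto\Lambda_k(p)$ is affine and $k\mapsto\Lambda_k(q)$ is concave. Their difference is convex there, so \eqref{eq:Delta} holds for every $k$. Thus $\Delta\le(1-\theta)\Delta$, and $\Delta=0$.
\end{proof}

\section{Smoothness of the conjugacy}\label{sec:smooth}

We keep the assumptions of Section \ref{sec:exp} until the first part of Theorem \ref{thm:main} is proved. By Proposition \ref{prop:exponents} and Theorem \ref{thm:cocycle}, there are numbers $0>\chi_1>\dots>\chi_l$ and a continuous invariant splitting $E^s(y_0)=E_1(\hat y)\oplus\dots\oplus E_l(\hat y)$ over $X$. For every $\e>0$ it satisfies
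\begin{equation}\label{eq:rates}
C_\e^{-1}e^{n(\chi_i-\e)}|w|\le|Df^nw|\le C_\e e^{n(\chi_i+\e)}|w|,\qquad w\in E_i,\ n\ge0.
\end{equation}

\begin{lemma}\label{lem:descend}
The spaces $E_i(\hat y)$ depend only on $y_0$.
\end{lemma}

\begin{proof}
The sum $E_{\ge i}$ is determined by forward growth rates, so it depends only on $y_0$. Since $E_i=E_{\le i}\cap E_{\ge i}$, it suffices to treat $E_{\le i}$ for $i<l$. Suppose that $y_0=y_0'$ and that $w\in E_{\le i}(\hat y)\setminus E_{\le i}(\hat y')$. Fix $\chi_{i+1}<\zeta'<\zeta<\chi_i$.

By a \emph{backward orbit along $\hat y$} we mean a sequence $\xi_0,\xi_{-1},\dots,\xi_{-n}$ with $\xi_j\in E^s(y_j)$ and $F_{y_j}(\xi_j)=\xi_{j+1}$. We make three observations.

(a) Along $\hat y'$, use norms adapted to \eqref{eq:rates}, and write $\xi=\xi^{\le}+\xi^{>}$ according to $E_{\le i}\oplus E_{>i}$. Choose $\gamma>0$ so that $w$ is interior to the cone $\|\xi^>\|\ge\gamma\|\xi^\le\|$. The inverse derivative strictly preserves this cone, and expands $\xi^>$ by a factor uniformly larger than $e^{-\zeta'}$. On small balls the nonlinear terms are uniformly $o(|\xi|)$. So there are $\eta',c>0$ such that any backward orbit along $\hat y'$ which starts in the cone and stays in the $\eta'$-balls satisfies
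$$
|\xi'_{-n}|\ge c\,e^{-\zeta'n}|\xi'_0|.
$$

(b) Put $\Theta_y(\xi)=H(\Phi_y(\xi))-H(y)\in L^s$. Since $f$ is special, this map is defined for $y\in\T^d$, and $\Theta_{fy}\circ F_y=A\circ\Theta_y$. By Lemmas \ref{lem:H} and \ref{lem:local}, the maps $\Theta_y$ and $\Theta_y^{-1}$ are defined on uniform balls and are equicontinuous. So there is $\eta>0$ with the following property. If $(\xi_j)$ is a backward orbit along $\hat y$ in the $\eta$-balls, then $\xi_j'=\Theta_{y'_j}^{-1}\Theta_{y_j}(\xi_j)$ is a backward orbit along $\hat y'$ in the $\eta'$-balls, with $\xi_0'=\xi_0$.

(c) Cut off the nonlinear terms of the maps $F_{y_j}$ and apply the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH}. It gives a $C^1$ disc $D\subset E^s(y_0)$ tangent to $E_{\le i}(\hat y)$ at $0$, and a constant $C$, with the following property. After decreasing $\eta$, every $\xi_0\in D$ with $Ce^{-\zeta n}|\xi_0|\le\eta$ has a backward orbit of length $n$ along $\hat y$ in the $\eta$-balls.

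For large $n$, choose $\xi_0\in D$ with $|\xi_0|=\eta e^{\zeta n}/C$ and with direction so close to $w$ that it lies in the cone of (a). Applying (c), (b) and (a) in turn gives $\eta'\ge(c\eta/C)\,e^{(\zeta-\zeta')n}$. This is false for large $n$.
\end{proof}

Thus $E^u\oplus E_1\oplus\dots\oplus E_l$ is a continuous, $\Z^d$-periodic, $DF$-invariant splitting of $T\R^d$. Its growth rates are uniformly separated, so it is $\beta$-H\"older for some $0<\beta<\min(\alpha,1)$.

\begin{proposition}\label{prop:C1}
The maps $R_v$ with $v\in\bigcup_nA^{-n}\Z^d$ are $C^{1+\beta}$ along $\cF^s$, with bounds independent of $v$.
\end{proposition}

\begin{proof}
Let $P_i(y):\R^d\to E_i(y)$ be the projection along the other bundles, and put $P=\sum_iP_i$. For $z$ in the local leaf of $y$, write $y_n=F^ny$ and $z_n=F^nz$, and define
$$
Q_n(y,z)=\sum_iDF^n(z)^{-1}P_i(z_n)P_i(y_n)DF^n(y).
$$
These are the usual approximations to stable holonomies, taken block by block. By invariance of the splitting,
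$$
Q_{n+1}-Q_n=\sum_iDF^n(z)^{-1}P_i(z_n)\big[DF(z_n)^{-1}DF(y_n)-\Id\big]P_i(y_n)DF^n(y).
$$
By \eqref{eq:rates} this has norm at most $Ce^{2\e n}\kappa^{\beta n}|y-z|^\beta$, which is summable for small $\e$. Also $Q_0=P(y)+O(|y-z|^\beta)$. Therefore
\begin{equation}\label{eq:Q}
\|Q_n(y,z)-P(y)\|\le C|y-z|^\beta\qquad\text{for all }n\ge0.
\end{equation}

Let $R=R_v$ with $v\in A^{-n}\Z^d$. Put $M(y)=DR(y)P(y)$ and $\|M\|_\infty=\max_y\|M(y)\|$. By equicontinuity and Lemma \ref{lem:local}, $Rz$ lies in the local leaf of $Ry$ whenever $z\in\cF^s(y)$ is close to $y$, uniformly in $v$.

By \eqref{eq:deck}, $DR(y)=DF^n(Ry)^{-1}DF^n(y)$, and $F^n(Ry)-F^n(y)\in\Z^d$. Since the $P_i$ are periodic, it follows that
$$
Q_n(Ry,Rz)\,M(y)=M(z)\,Q_n(y,z).
$$
We also have $P(Ry)M(y)=M(y)$ and $M(z)P(z)=M(z)$. So \eqref{eq:Q} gives
\begin{equation}\label{eq:M}
\|M(y)-M(z)\|\le C\big(|y-z|^\beta+|Ry-Rz|^\beta\big)\|M\|_\infty,
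\end{equation}
with $C$ independent of $v$.

Choose a point $y$ and a unit vector $w\in E^s(y)$ with $|M(y)w|\ge c\|M\|_\infty$, where $c=1/\max\|P\|$. Consider the curve $t\mapsto R(\Phi_y(tw))$. By \eqref{eq:M} and equicontinuity, there is $s>0$ independent of $v$ such that, for $0\le t\le s$, this curve has diameter at most $1$ and its velocity differs from $M(y)w$ by at most $\frac c2\|M\|_\infty$. Integrating gives $\frac c2s\|M\|_\infty\le1$.

So the maps $R_v$ are uniformly Lipschitz along $\cF^s$. Then \eqref{eq:M} shows that their derivatives are uniformly $\beta$-H\"older along $\cF^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Lemma \ref{lem:dense} and Proposition \ref{prop:C1}, Lemma \ref{lem:average} applies with $r=1+\beta$. Differentiating $h\circ f=A\circ h$ along $E^s$ gives the remaining assertions.
\end{proof}

For the rest of this section, $f$ is any special $C^\infty$ Anosov map, possibly invertible. For a map $u:\R^d\to\R^d$ which is $C^\infty$ on each stable leaf, put $|u|_j=\sup_y\|D^j(u\circ\Phi_y)(0)\|$. Let
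$$
M_r(v)=\max_{1\le j\le r}|R_v|_j,
$$
with $M_r(v)=\infty$ if $R_v$ is not $C^\infty$ on each stable leaf. This quantity depends only on $v$ modulo $\Z^d$. The transition maps between the charts are uniformly $C^\infty$. Hence a constant times $M_r(v)$ bounds the derivatives of $R_v\circ\Phi_y$ of orders $1,\dots,r$ on the whole chart.

\begin{lemma}\label{lem:bootstrap}
There are $N$ and $r_0$ such that for every $r\ge r_0$ there is $C_r$ with
$$
M_r(v)\le\tfrac12M_r(A^Nv)+C_r\qquad\text{for all }v\in\R^d.
$$
\end{lemma}

\begin{proof}
Choose $N$ with $\|DF^N|_{E^s}\|\le1/2$, and then $r_0\ge2$ with $2^{-r_0}\sup\|DF^{-N}\|\le1/4$. Fix $r\ge r_0$. Put $u=R_{A^Nv}$ and $M=M_r(A^Nv)$, which we may assume finite. We have
$$
R_v\circ\Phi_y=F^{-N}\circ(u\circ\Phi_{F^Ny})\circ F^N_y.
$$
Differentiate this at $0$ at most $r$ times. Only one term contains an $r$-th derivative of $u$, and its norm is at most $M/4$. So
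\begin{equation}\label{eq:faa}
M_r(v)\le\tfrac14M+C\sum|u|_{j_1}\cdots|u|_{j_k},
\end{equation}
where the sum is over $1\le j_1,\dots,j_k<r$ with $j_1+\dots+j_k\le r$. Here and below, $C$ depends only on $f$ and $r$.

Let $0<\e<1$. By equicontinuity there is $s_0\in(0,a)$, independent of $v$ and $y$, such that $u\circ\Phi_y$ oscillates by at most $\e$ on the $s_0$-ball. Taylor's formula and the equivalence of norms on polynomials of degree less than $r$ give
$$
|u|_j\le C\big(\e s^{-j}+Ms^{r-j}\big),\qquad 0<s\le s_0,\quad 1\le j<r.
$$
Suppose that $M\ge\max(1,\e s_0^{-r})$. Taking $s=(\e/M)^{1/r}$ gives $|u|_j\le C\e^{1-j/r}M^{j/r}$.

A product in \eqref{eq:faa} with $j_1+\dots+j_k=r$ has $k\ge2$, so it is at most $C\e M$. Every other product is at most $CM^{1-1/r}$. Hence
$$
M_r(v)\le\big(\tfrac14+C\e\big)M+CM^{1-1/r}.
$$
Fix $\e$ with $C\e\le1/8$. The right-hand side is then at most $M/2$ plus a constant. If instead $M<\max(1,\e s_0^{-r})$, then \eqref{eq:faa} bounds $M_r(v)$ by a constant.
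\end{proof}

\begin{proposition}\label{prop:group}
The set
$$
\mathcal K=\Big\{v\in\R^d:\ \sup_{n\ge0}M_r(A^nv)<\infty\text{ for every }r\Big\}
$$
is a closed subgroup of $\R^d$ containing $\bigcup_nA^{-n}\Z^d$. If $\mathcal K=\R^d$, then $H$ is $C^\infty$ along $\cF^s$, and $DH|_{E^s}$ is invertible.
\end{proposition}

\begin{proof}
By \eqref{eq:deck}, $\mathcal K$ contains every $A^{-n}\Z^d$. By the chain rule it is closed under addition, and clearly $A\mathcal K\subset\mathcal K$. Iterating Lemma \ref{lem:bootstrap} gives $M_r\le2C_r$ on $\mathcal K$ for all $r\ge r_0$. These bounds do not depend on $v$, so $\mathcal K$ is closed by the Arzel\`a--Ascoli theorem. A nonempty closed subsemigroup of $\T^d$ is a subgroup, so $\mathcal K$ is a subgroup. The last assertion follows from Lemma \ref{lem:average}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By Lemma \ref{lem:dense} and Proposition \ref{prop:group}, $\mathcal K=\R^d$, so $H$ is $C^\infty$ along $\cF^s$. Let $H^s$ be the $L^s$-component of $H$. It is constant on unstable leaves, so it is $C^\infty$ by Journ\'e's lemma. Its derivative is invertible on $E^s$ and vanishes on $E^u$. Hence $E^u=\ker DH^s$ is a $C^\infty$ bundle.
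\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abc}]
Every $R_{A^{-n}\rho}=F^{-n}\circ R_\rho\circ F^n$ is $C^\infty$. By Lemma \ref{lem:bootstrap}, $\sup_{n\ge0}M_r(A^{-n}\rho)<\infty$ for every $r$. Suppose that $A^{-n_j}\rho\to v$ modulo $\Z^d$ with $n_j\to\infty$. Then $A^{n-n_j}\rho\to A^nv$ modulo $\Z^d$ for each $n\ge0$, so $v\in\mathcal K$.

If $\mathcal K\ne\R^d$, some $m\in\Z^d\setminus\{0\}$ satisfies $\langle m,\mathcal K\rangle\subset\Z$. Then $\langle m,A^{-n}\rho\rangle\to0$ modulo $1$, contrary to the assumption. So $\mathcal K=\R^d$, and $h$ is $C^\infty$ along stable leaves. The same argument for $f^{-1}$ treats unstable leaves. By Journ\'e's lemma $h$ is $C^\infty$. Its derivative maps $E^s$ onto $L^s$ and $E^u$ onto $L^u$, so $h$ is a diffeomorphism.
\end{proof}

\section{Equivalent conditions for being special}\label{sec:equiv}

The following theorem combines the two directions and contains Corollary \ref{cor:simple}.

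\begin{theorem}\label{thm:equiv}
Let $f$ be a non-invertible $C^{1+\alpha}$ Anosov map with irreducible linearization $A$. The following are equivalent:
\begin{enumerate}
\item $f$ is special;
\item $f$ is topologically conjugate to $A$;
\item $f$ is conjugate to $A$ by a homeomorphism which is a $C^{1+\text{\rm H\"older}}$ diffeomorphism along stable leaves;
\item $Df|_{E^s}$ is cohomologous to $A|_{L^s}$.
\end{enumerate}
If the stable eigenvalues of $A$ are real with distinct moduli, these are also equivalent to:
\begin{enumerate}
\item[5.] every periodic point of $f$ has the stable Lyapunov exponents of $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Items 1 and 2 are equivalent by Lemma \ref{lem:H}, and item 3 implies item 2. By Theorem \ref{thm:main}, item 1 implies items 3, 4 and 5. By Proposition \ref{prop:converse}, item 4 implies item 1. It remains to derive item 1 from item 5.

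Theorem \ref{thm:cocycle} splits $E^s$ over $X$ into H\"older line bundles $E_i$. By the Liv\v sic theorem, each $E_i$ has a continuous norm which $Df$ multiplies by exactly $\mu_i$. Projecting $E_{\ge i}$ to $E_i$ and identifying $E_i$ isometrically with $L_i$ defines the forms $\omega_i$ of Section \ref{sec:int} up to sign. As there, they depend only on $y_0$, now up to sign.

Choose the signs continuously on $\R^d$. Then $\omega_i(y+m)=\pm\omega_i(y)$, with a sign independent of $y$. So $\omega_i$ is $2\Z^d$-periodic, and $(F^2)^*\omega_i=A^2\omega_i$ on $E_{\ge i}$. The proof of Claim \ref{clm:linear} applies with $F^2$ and $2\Z^d$ in place of $F$ and $\Z^d$.

For $m\in\Z^d$ we have $I_i(y+m,z+m)=\pm I_i(y,z)$. Hence $\pi_i(\delta_m(x+t)-\delta_m(x))$ equals $0$ for all $t\in L_i$, or equals $-2t$ for all $t\in L_i$. The second case is impossible because $\delta_m$ is bounded. The proof now ends as for Proposition \ref{prop:converse}.
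\end{proof}

Finally, the hypothesis of Theorem \ref{thm:main} cannot be weakened.

\begin{proposition}\label{prop:sharp}
Let $A$ be a hyperbolic endomorphism of $\T^d$ which is not totally non-invertible. Then arbitrarily close to $A$ there is a special $C^\infty$ Anosov map with a fixed point whose stable exponents differ from those of $A$.
\end{proposition}

\begin{proof}
Write the characteristic polynomial as $p_1p_2$, where $p_1$ collects all irreducible factors with constant term $\pm1$. Then $\R^d=V_1\oplus V_2$ with $V_j=\ker p_j(A)$, and $V_1\ne0$. The projection of $\Z^d$ to $V_1$ is a lattice $\Omega$, and $A$ induces an Anosov automorphism of $V_1/\Omega$.

Let $G:V_1\to V_1$ lift a small smooth perturbation of this automorphism, with $G(0)=0$ and $DG(0)=(1+\e)A|_{V_1}$. By structural stability, $G$ is conjugate to $A|_{V_1}$ by a homeomorphism $H_1$ which commutes with $\Omega$. The map $F=G\times A|_{V_2}$ descends to an Anosov map of $\T^d$, and $H_1\times\Id$ descends to a conjugacy with $A$. Since $A|_{V_1}$ has stable eigenvalues, the stable exponents at $0$ have changed.
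\end{proof}

\begin{remark}
We do not know whether item 5 of Theorem \ref{thm:equiv} implies item 1 for every irreducible $A$. Our arguments also do not apply to a conjugacy between two non-special maps, since they rely on the equicontinuity of the deck transformations.
\end{remark}

\end{document}
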